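\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Variation bounds along monomial curves]{Sharp variation-norm bounds for polynomial Carleson operators along monomial curves}
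\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We regard the Hilbert transform along $(t,t^m)$, modulated by a polynomial phase of bounded degree, as a function of any one coefficient of the phase. We show that its $r$-variation, maximized over all the other coefficients and over all truncations, is bounded on $L^p(\R^2)$ if and only if $r>2$ and $r'<p<\infty$. No combination of curve and phase is excluded, and every parameter may depend on both variables. The proof combines a single-scale inverse theorem with an orthogonality argument that loses less than any power of the number of phases involved.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical background}
The theorem of Carleson \cite{Car} and Hunt \cite{Hunt} bounds the maximally modulated Hilbert transform on $L^p(\R)$ for $1<p<\infty$. Polynomial modulations without a linear term were treated by Stein and Wainger \cite{SW01}, and general ones by Lie \cite{Lie} and Zorin-Kranich \cite{ZK}. Pierce and Yung \cite{PY} began the study of such operators along paraboloids. For further results in ambient dimension at least three, see \cite{AMPY,Be2,HL2,Zha,Zhu}.

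In the plane, Guo, Pierce, Roos and Yung \cite{GPRY} considered
\[
H_N^{m,d}f(x,y)=p.v.\int_\R f(x-t,y-t^m)e^{iNt^d}\frac{dt}t
\]
and proposed the inequality
\begin{equation}\label{goal}
\Big\|\sup_{N\in\R}|H^{m,d}_Nf|\Big\|_p\le C\|f\|_p,\qquad 1<p<\infty.
\end{equation}
Their main theorems give a partial form of \eqref{goal}, in which $N$ depends on only one of $x,y$, for most pairs $(m,d)$. The full inequality was later proved for $(m,d)=(2,3)$ by Beltran, Guo and Hickman \cite{BGH}, and whenever $1,m,d$ are distinct by Hsu and Lie \cite{HL1}. Recently Hsu and Lie \cite{HL2} settled $m=d=2$. They pose as an open problem the case $(m,d)=(2,1)$, which has a quadratic modulation symmetry.

On the line, much more than a maximal inequality is known. For a function $F$ on an ordered set, put
\[
V^r_M(F)=\sup|F|+\sup_{N_0\le\dots\le N_M}\Big(\sum_{k=1}^M|F(N_k)-F(N_{k-1})|^r\Big)^{1/r},\qquad V^r(F)=\sup_MV^r_M(F).
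\]
The $r$-variation in $N$ of $p.v.\int f(x-t)e^{iNt^d}dt/t$ is bounded on $L^p(\R)$ for $r>2$ and $r'<p<\infty$. This is due to Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW} for $d=1$, and to Guo, Roos and Yung \cite{GRY} for $d\ge2$. A different quantity, the variation in the truncation parameter, is estimated for general polynomial phases in \cite{BJT}. Our aim is to obtain the variational estimate in $N$ along curves, in the same range as on the line.

\subsection{Statements of main results}
Let $m,d,D$ be positive integers, and let $\cP$ be the space of real polynomials of degree at most $D$ without constant term. For a Schwartz function $f$ on $\R^2$, define
\begin{gather*}
H^P_{a,b}f(x,y)=\int_{a<|t|<b}f(x-t,y-t^m)e^{iP(t)}\frac{dt}t,\\
\mathscr V^rf(x,y)=\sup_{0<a<b}\ \sup_{P\in\cP}\ V^r\big(N\mapsto H^{P+Nt^d}_{a,b}f(x,y)\big).
\end{gather*}

\begin{thm}\label{main}
Let $m,d,D\ge1$. If $2<r<\infty$ and $r'<p<\infty$, then
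\[
\|\mathscr V^rf\|_p\le C\|f\|_p,
\]
where $C$ depends only on $m,d,D,p,r$.
\end{thm}

The range cannot be enlarged, even if both suprema are dropped.

\begin{thm}\label{sharp}
Let $m,d\ge1$, $1\le r<\infty$ and $1\le p\le\infty$. If $\|V^r(N\mapsto H_N^{m,d}f)\|_p\le C\|f\|_p$ for all Schwartz $f$, then $r>2$ and $r'<p<\infty$.
\end{thm}

\begin{remark}
These theorems settle the strong type estimates. We do not prove endpoint substitutes, such as a Lorentz space bound at $p=r'$ or a jump inequality at $r=2$. The argument of Section \ref{sec:single} uses that the curve is planar.
\end{remark}

\subsection{Consequences of the variational bound}
Taking $r$ large in Theorem \ref{main} gives
\[
\Big\|\sup_{a,b}\sup_{P\in\cP}|H^P_{a,b}f|\Big\|_p\le C\|f\|_p,\qquad1<p<\infty.
\]
This contains \eqref{goal} for all $m,d$, and hence Theorems 1.1 and 1.2 of \cite{GPRY} and the cases left open there. It also bounds the quadratic Carleson operator along the parabola. Theorem \ref{main} says more: at almost every point, the number of jumps of size $\lambda$ made by $N\mapsto H^{P+Nt^d}_{a,b}f$ is $O(\lambda^{-r})$, uniformly in $P,a,b$.

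Theorem \ref{main} also implies its analogue on the line (Section \ref{sec:ded}). Thus the estimates of \cite{OSTTW,GRY} quoted above remain true, in the same range, with a supremum over all the other coefficients of the phase inside the norm.

\section{Overview of the methods}

\subsection{Symmetries of the operators}
Outside Section \ref{sec:ded} we assume $m\ge2$ and $D\ge d$, and $x,y$ denote points of $\R^2$. Put $\ga(t)=(t,t^m)$. Fix a smooth even function $\psi$, supported in $1/2\le|t|\le2$, with $\sum_j\psi(2^{-j}t)=1$ for $t\ne0$. After a reflection, our operators are built from
\[
T_j^Pf(x)=\int f(x+\ga(t))e^{iP(t)}\psi(2^{-j}t)\frac{dt}t,\qquad T_j=T_j^0,\qquad T^P_J=\sum_{j\in J}T_j^P.
\]
For $P=\sum a_kt^k$ let $\|P\|_j=\max_k2^{jk}|a_k|$.

The problem is invariant under translations and the dilations $(\lambda x_1,\lambda^mx_2)$. To describe the modulation symmetries, let $\cQ$ be the space of real polynomials $\Phi$ on $\R^2$ such that
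\[
\Phi[x](t):=\Phi(x+\ga(t))-\Phi(x)
\]
belongs to $\cP$ for every $x$. This space is finite-dimensional, because $\Phi(\ga(s)+\ga(t))$ determines $\Phi$ and has degree at most $D$ in each variable. For $\Phi\in\cQ$,
\begin{equation}\label{symm}
T_j^Pf(x)=e^{-i\Phi(x)}\,T_j^{P-\Phi[x]}(e^{i\Phi}f)(x).
\end{equation}

\subsection{Method of proof: a single scale}
The key lemma says that \eqref{symm} is the only obstruction to cancellation.

\begin{lemma}\label{key}
There is $c>0$ with the following property. Let $R\ge1$, let $E\subset[0,1]^2$ and $x\mapsto P_x\in\cP$ be measurable, and suppose that
\[
|\{x\in E:\|P_x-\Phi[x]\|_0\le R\}|\le1/R\quad\text{for all }\Phi\in\cQ.
\]
Then $\|T_0^{P_x}f(x)\|_{L^2(E)}\lesssim R^{-c}\|f\|_2$.
\end{lemma}

As in Hsu and Lie \cite{HL1}, we pass from the oscillatory integral to a sublevel set problem. Here that problem has solutions, and we must classify them. Locally it becomes an equation for a function homogeneous of degree two, whose irregular solutions come from derivations of $\R$, as in the work of Kurepa \cite{Kur}. We exclude approximate derivations by a lemma of Gowers \cite{Gow} and the ratio set argument of sum-product theory (compare \cite{BKT}). An induction on the size of $P_x$ then gives the lemma.

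\subsection{Method of proof: many scales}
It suffices to bound $V^2_M$ with a loss $M^\ep$. Following Fefferman \cite{Fef} and its polynomial versions \cite{Lie,ZK}, we select the phases that are used on sets of large density, and sort them into logarithmically many families of separated trees and antichains. Phases of density below a large negative power of $M$ contribute an error. The others are handled by one Bessel inequality. The singularity of the kernel is removed by averaging logarithmically many scales further down; the exchange of such a mollification for a logarithmic loss appears in Becker \cite{Be1,Be2}. Within a tree we separate long and short variations, as in \cite{GRY}.

\section{Preliminaries}

\subsection{Notation}
Implicit constants, and the constants $c,C>0$, may depend on $m,d,D,\psi$ and on the exponents in use. They never depend on the large integer $j_0$ to which we truncate: sums of the operators $T_j^P$ run over \emph{scales} $j\in[-j_0,j_0]$, and $J$ denotes an interval of scales. All sets and linearizing functions are measurable. Each finite-dimensional space of polynomials carries a fixed norm $\|\cdot\|$. For a real polynomial $F$ of bounded degree on a unit cube we use the bounds
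\begin{equation}\label{poly}
|\{|F|\le\eta\|F\|\}|\lesssim\eta^c,\qquad\Big|\int e^{iF}\Big|\lesssim(\operatorname{osc}F)^{-c};
\end{equation}
see \cite[\S2]{SW01}.

\subsection{Dyadic decomposition}
A \emph{box} $Q$ of scale $j=j(Q)$ is a dyadic rectangle of size $2^j\times2^{mj}$. Its parent is $\widehat Q$, and $I_j(x)$ is the box of scale $j$ containing $x$. Let $\E_j$ denote averaging over the boxes of scale $j$. Put $\Delta_j=\E_{j-1}-\E_j$ and $\E^*f=\sup_j\E_j|f|$.

Let $Q^+$ and $Q^*$ be the concentric dilates of $Q$ by the factors $2^{m+1}+1$ and $3(2^{m+1}+1)$. On $Q$, the function $T^P_{j(Q)}f$ depends only on $f\one_{Q^+}$. Write $Q\prec Q'$ if $Q^*\subset Q'^*$. This holds if $Q\subset Q'$. It also holds if $Q^+$ meets $Q'^+$ and $j(Q)<j(Q')$.

For $\Phi\in\cQ$ let $\|\Phi\|_Q$ be the oscillation of $\Phi$ on $Q^*$; it is monotone with respect to $\prec$. If $Q\prec Q'$ and $k=j(Q')-j(Q)$, then
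\begin{equation}\label{scale}
2^{-Ck}\|\Phi\|_{Q'}\lesssim\|\Phi\|_Q\lesssim2^{-k}\|\Phi\|_{Q'}.
\end{equation}
By equivalence of norms modulo constants and \eqref{poly}, for nonconstant $\Phi$ and $j=j(Q)$,
\begin{equation}\label{sub}
\sup_{x\in Q}\|\Phi[x]\|_j\approx\|\Phi\|_Q,\qquad|\{x\in Q:\|\Phi[x]\|_j\le\eta\|\Phi\|_Q\}|\lesssim\eta^c|Q|.
\end{equation}

Define
\[
A_jf(x)=\int_{2^{j-1}\le|t|\le2^{j+1}}f(x+\ga(t))\frac{dt}{|t|},\qquad
B_jf(x)=\sum_\pm\int_{1/2}^2\Big|\int_{1/2}^uf(x+\ga(\pm2^jt))\,dt\Big|du.
\]
The mean value theorem, van der Corput's lemma and integration by parts give
\begin{gather}
|(T_j^P-T_j)f|\lesssim\min(1,\|P\|_j)A_j|f|,\qquad|T_j^P1|\lesssim\min(\|P\|_j,\|P\|_j^{-c}),\label{triv}\\
|T_jf|\lesssim B_jf,\qquad|(T_j^P-T_j)f|\lesssim\|P\|_jB_jf.\label{parts}
\end{gather}
Suppose $\E$ averages over a grid of rectangles of diameter at most $\rho\le1$. By the Poincar\'e inequality and duality, $\|f-\E f\|_{H^{-1}}\lesssim\rho\|f\|_2$. The measure $dt$ on an arc of $\ga$ over $\pm[1/2,2]$ has Fourier decay of order $1/2$. Hence, uniformly for intervals $I\subset\pm[1/2,2]$,
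\begin{equation}\label{smooth}
\Big\|\int_I(f-\E f)(x\pm\ga(t))\,dt\Big\|_2\lesssim\rho^{1/2}\|f\|_2.
\end{equation}
In the other direction, if $h=\E_{j+s}h$ with $s\ge0$, then $h$ is constant on $I_j(x)^+$ for all but a proportion $O(2^{-s})$ of the points $x$ in each box of scale $j+s$. Applying these two facts to the martingale differences of $f$, we get for $s\ge0$
\begin{equation}\label{sq}
\sum_j\|B_j(f-\E_{j-s}f)\|_2^2+\sum_j\big\|A_j|\E_{j+s}f-\E_{j+s}f(x)|(x)\big\|_{L^2(dx)}^2\lesssim2^{-s}\|f\|_2^2.
\end{equation}
Since $T_j1=T_j^*1=0$, they also give $\|T_j\Delta_{j+s}\|_{2\to2}+\|\Delta_{j+s}T_j\|_{2\to2}\lesssim2^{-|s|/2}$ for $s\in\Z$. For $r>2$, L\'epingle's inequality \cite{Lep} bounds $V^r(k\mapsto\E_kf)$ on $L^2$. Consequently
\begin{equation}\label{Uus}
\cU_{u,s}f:=V^r\Big(k\mapsto\sum_{j\ge k}\Delta_{j+u}T_j\Delta_{j+s}f\Big)\quad\text{satisfies}\quad\|\cU_{u,s}f\|_2\lesssim2^{-(|u|+|s|)/4}\|f\|_2.
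\end{equation}

\subsection{Vector-valued inequalities and other known results}

\begin{letterthm}[\cite{SW78,Lit}]\label{thmA}
The operator $\mathscr Mf=\sup_jA_j|f|$ is bounded on $L^p$ for $p>1$, and $A_0$ maps $L^{3/2}$ to $L^3$. The same holds for the adjoints $A_j^*$.
\end{letterthm}

By interpolation and H\"older's inequality, for every set $E$ and every linear $T$ with $\|T\|_{3/2\to3}\lesssim1$,
\begin{equation}\label{improve}
\|\one_EA_0\|_{2\to2}+\|A_0\one_E\|_{2\to2}\lesssim|E|^{1/6},\qquad\|T\|_{2\to2}\lesssim\|T\|_{\infty\to1}^{1/4}.
\end{equation}

For $r>2$ let
\[
\cU f=V^r\Big(k\mapsto\sum_{j\ge k}T_jf\Big)+V^r(k\mapsto\E_kf)+\Big(\sum_j|\Delta_jf|^2\Big)^{1/2}.
\]
The next estimate follows from standard theory; we verify it in Section \ref{sec:app}.

\begin{letterthm}\label{thmB}
For $1<p,q<\infty$ we have $\|(\sum_k|\cU f_k|^q)^{1/q}\|_p\lesssim\|(\sum_k|f_k|^q)^{1/q}\|_p$.
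\end{letterthm}

\begin{letterthm}[{\cite[Corollary 7.6]{Gow}}]\label{thmC}
Let $n$ be prime, $B\subset\Z/n\Z$ and $\phi:B\to\Z/n\Z$. Suppose that at least $\delta n^3$ quadruples in $B$ satisfy $b_1+b_2=b_3+b_4$ and $\phi(b_1)+\phi(b_2)=\phi(b_3)+\phi(b_4)$. Then $\phi$ is a Freiman homomorphism of order $8$ on a subset of $B$ of size at least $c\delta^Cn$.
\end{letterthm}

\subsection{Two elementary variation bounds}

\begin{lemma}\label{short}
If $\chi:\R\to\{0,1\}$ has at most $n$ discontinuities in every interval of length $2^{-jd}$, then
\[
V^2\big(N\mapsto\chi(N)T_j^{P+Nt^d}f(x)\big)^2\lesssim(n+1)A_j(|f|^2)(x).
\]
Here $\psi$ may be replaced by any bounded function with the same support.
\end{lemma}

\begin{proof}
Take $j=0$ and $F(N)=T_0^{P+Nt^d}f(x)$. Substituting $t^d$ for $t$ on each half-line and using Plancherel's theorem, we get $\|F\|_2^2+\|F'\|_2^2\lesssim A_0(|f|^2)(x)$. On the other hand,
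\[
V^2(\chi F)^2\lesssim\sum_{k\in\Z}\Big((n+1)\sup_{[k,k+1]}|F|^2+\int_k^{k+1}|F'|^2\Big)\lesssim(n+1)(\|F\|_2^2+\|F'\|_2^2).\qedhere
\]
\end{proof}

By \eqref{triv}, the numbers $\mathfrak m_J(P)=T_J^P1$ are uniformly bounded.

\begin{lemma}\label{const}
Uniformly in $P$ and $J$, we have $V^2_M(N\mapsto\mathfrak m_J(P+Nt^d))\lesssim\log^2(2M)$.
\end{lemma}

\begin{proof}
We may assume that $P$ has no $t^d$ term, and treat only $N>0$. Let $n\le\infty$ and $k=k(N)$ be the largest integers with $\|P\|_n\le1$ and $N2^{kd}\le1$. Put $K=C\log(2M)$. By \eqref{triv}, up to $O(1/M)$ only the scales within $K$ of $\min(k,n)$ contribute. So by Lemma \ref{short} the variation is $O(K)$ on each interval where $k(N)$ is constant. We use this for the $O(K)$ values of $k$ within $2K$ of $n$ or of an endpoint of $J$.

The remaining $N$ form at most four intervals, and on each of them the function is within $O(1/M)$ of a constant. If $k>n+2K$, the constant is $\mathfrak m_J(P)$. If $k<n-2K$, it is $p.v.\int e^{it^d}dt/t$ when $k\in J$, and $0$ otherwise.
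\end{proof}

\section{The multi-scale argument: Theorem \ref{main}}

In this section we assume Lemma \ref{key}, whose proof occupies Section \ref{sec:single}. Here $X\lessapprox Y$ means that $X\le C_\ep R^\ep Y$ for every $\ep>0$.

\subsection{Reduction to finitely many phases}
Fix a bounded set $G$. A \emph{top} is a pair $\tau=(Q_\tau,\Phi_\tau)$, where $Q_\tau$ is a box with $|j(Q_\tau)|\le j_0$ and $\Phi_\tau\in\cQ$. An \emph{$R$-system} is a finite family of tops with $\sum_\tau|Q_\tau|\le R|G|$. A top in such a system \emph{captures} $(x,P,j)$ if
\[
I_j(x)\subset Q_\tau\quad\text{and}\quad\|P-\Phi_\tau[x]\|_j\le R.
\]
It then also captures $(x,P,j')$ for $j'<j$.

Given $G'\subset G$ and $x\mapsto P_x$, call $(x,j)$ \emph{$\Gamma$-light} if for every $\Phi\in\cQ$ with $\|P_x-\Phi[x]\|_j\le\Gamma$ and every scale $k\ge j$,
\begin{equation}\label{light}
|\{x'\in G'\cap I_k(x):\|P_{x'}-\Phi[x']\|_k\le\Gamma\}|\le2|I_k(x)|/\Gamma.
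\end{equation}
Apply Lemma \ref{key} on each box of scale $j$. If $(x,j)$ is $\Gamma$-light for all $x\in E\subset G'$, we obtain
\begin{equation}\label{decay}
\|T_j^{P_x}f(x)\|_{L^2(E)}\lesssim\Gamma^{-c}\|f\|_2.
\end{equation}

\begin{lemma}\label{select}
Let $P^0,\dots,P^M:G\to\cP$, and let $\Gamma\ge M+1$ be large. There are a $\Gamma^{C_0}$-system and a set $\Omega'$ with $|\Omega'|\le|G|/\Gamma$ such that, for $G'\subset G\setminus\Omega'$, the pair $(x,j)$ is $\Gamma$-light for $P^k$ whenever $(x,P^k_x,j)$ is not captured.
\end{lemma}

\begin{proof}
We run through the scales $j$ in decreasing order, marking pairs $(x,k)$ as we go. Suppose that for some $k$, some $\Phi$ and some box $Q$ of scale $j$, the set of $x\in G\cap Q$ with $(x,k)$ unmarked and $\|P^k_x-\Phi[x]\|_j\le\Gamma$ has measure greater than $|Q|/\Gamma$. Then select $(Q,\Phi)$, mark these pairs, and repeat. No pair is marked twice, so $\sum|Q_\tau|\le\Gamma^2|G|$. Let $\Omega'=\{\sum\one_{Q_\tau}>\Gamma^3\}$.

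Suppose that \eqref{light} fails for $P^k$, $\Phi$ and a box $Q\supset I_j(x)$. A part of the set in \eqref{light} of measure at least $|Q|/\Gamma$ was marked by tops with $Q_\tau\supset Q$, and there are at most $\Gamma^3$ such tops. For one of them, $\|(\Phi-\Phi_\tau)[x']\|_{j(Q)}\le2\Gamma$ on a set of measure $\Gamma^{-4}|Q|$. By \eqref{sub}, $\|\Phi-\Phi_\tau\|_Q\lesssim\Gamma^C$. Hence $\tau$ captures $(x,P_x^k,j)$ if $C_0$ is large.
\end{proof}

\begin{prop}\label{prop}
Fix $1<p<\infty$ and let $R$ be large. For every $R$-system there is a set $\Omega$ with $|\Omega|\lesssim|G|/R$ such that the following hold for all $G'\subset G\setminus\Omega$ and all functions $P_x$ and $J(x)$.
\begin{enumerate}
\item[(a)] If $(x,P_x,j)$ is captured for all $j\in J(x)$, then $Tf(x)=\one_{G'}(x)T^{P_x}_{J(x)}f(x)$ satisfies $\|T\|_{q\to q}\lessapprox1$ for every $1<q<\infty$.
\item[(b)] If in addition $(x,j)$ is $\Gamma$-light for all $j\in J(x)$, where $2\le\Gamma\le R$, then $\|T\|_{2\to2}\lessapprox\Gamma^{-c}$.
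\item[(c)] Let $p>2$. For $x\notin\Omega$ there are sets $\mathcal J(x,P)$, each a union of $O(\log R)$ intervals containing all captured scales, such that $U_J^Pf(x)=\sum_{j\in J\cap\mathcal J(x,P)}T_j^Pf(x)$ satisfies, for $M\le R$,
\[
\big\|V^2_M\big(N\mapsto U^{P_x+Nt^d}_{J(x)}f(x)\big)\big\|_{L^2(G')}\lessapprox|G|^{1/2-1/p}\|f\|_p.
\]
\end{enumerate}
\end{prop}

The sets $\mathcal J(x,P)$ depend only on the system and on $p$.

\begin{proof}[Proof of Theorem \ref{main} for $m\ge2$]
We claim that
\begin{align}
\Big\|\sup_{J,P}|T_J^Pf|\Big\|_p&\lesssim\|f\|_p,&&1<p<\infty,\label{end1}\\
\Big\|\sup_{J,P}V^2_M(N\mapsto T_J^{P+Nt^d}f)\Big\|_p&\lesssim_\ep M^\ep\|f\|_p,&&2<p<\infty.\label{end2}
\end{align}
A sharp truncation differs from some $T_J^P$ by $O(1)$ single-scale terms. These are $O(\mathscr Mf)$, and by Lemma \ref{short} their $2$-variation is $O(\mathscr M(|f|^2)^{1/2})$. So both bounds pass to $H^P_{a,b}$ as $j_0\to\infty$. Choose $r_0\in(2,r)$ with $r_0'<p$. Linearizing and interpolating gives \eqref{end2} for this $p$, with $V^{r_0}_M$ in place of $V^2_M$. The $k$th largest increment of $F$ along a partition is at most $k^{-1/r_0}V^{r_0}_{2k}(F)$. Therefore $V^r(F)\lesssim\sum_MM^{1/r-1/r_0}V^{r_0}_M(F)$, with $M$ running over powers of two, and the theorem follows.

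To prove \eqref{end2}, it suffices by Marcinkiewicz interpolation to prove weak type bounds. Let $G$ be a bounded subset of a level set, and linearize on $G$ by $J(x)$ and $P^k_x=P_x+N_k(x)t^d$, $0\le k\le M$. Apply Lemma \ref{select} with $\Gamma=2^\ell$ for each $\ell\ge\ell_0$. Remove from $G$ all the resulting sets $\Omega'$ and $\Omega$. If $\ell_0$ is large, the remainder $G'$ has measure at least $|G|/2$.

Fix $k$. Let $b_\ell(x)$ be the largest scale $j$ at which $(x,P^k_x,j)$ is captured by one of the systems $\ell_0,\dots,\ell$, or $-j_0-1$ if there is none. The scales in $(b_{\ell-1},b_\ell]$ are captured by system $\ell$ and are $2^{\ell-1}$-light. By (a), (b) and interpolation, any subinterval of them gives an operator of norm $O(2^{-c\ell})$ from $L^p$ to $L^p(G')$. By \eqref{decay} and interpolation, the scales above $b_\ell$ contribute $O(j_02^{-c\ell})$, which tends to zero as $\ell\to\infty$. So, with $U$ defined by system $\ell_0$,
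\[
\big\|T^{P^k_x}_{J(x)}f-U^{P^k_x}_{J(x)}f\big\|_{L^p(G')}\lesssim\ell_02^{-c\ell_0}\|f\|_p.
\]
Take $\ell_0=\lceil C\log(2M)\rceil$ and sum over $k$. Together with (c), this bounds the integral over $G'$ of the linearized variation by $C_\ep M^\ep|G|^{1/p'}\|f\|_p$, which is the weak type estimate. The proof of \eqref{end1} is the same, with $\ell_0$ constant and with (a) applied to the scales up to $b_{\ell_0}$.
\end{proof}

\subsection{Trees and fringe}
We begin the proof of Proposition \ref{prop}. Choose parameters
\[
R\ll2^{L_1}\ll S_1\ll2^{L_2}\ll S_2\ll2^{L_3},
\]
each comparable to a sufficiently large fixed power of the preceding one. In particular the integers $L_i$ are $O(\log R)$.

Let $\Lambda(Q)=\{\tau:Q\prec Q_\tau\}$, and call $Q$ \emph{admissible} if $\#\Lambda(Q)\le R^2$. We put into $\Omega$ the set $\{\sum\one_{Q_\tau^*}>R^2\}$. Then every box that is not contained in $\Omega$ is admissible. We enlarge $\Omega$ so that for $x\notin\Omega$ and $\sigma,\tau\in\Lambda(I_j(x))$,
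\begin{equation}\label{generic}
\|(\Phi_\sigma-\Phi_\tau)[x]\|_j\le2S_1\quad\Longrightarrow\quad\|\Phi_\sigma-\Phi_\tau\|_{I_j(x)}\le S_2.
\end{equation}
If this fails, let $Q\subset I_j(x)$ be the largest box containing $x$ with $\|\Phi_\sigma-\Phi_\tau\|_Q\le S_2$. By \eqref{scale} and \eqref{sub}, $x$ lies in a subset of $Q$ of measure $O((S_1/S_2)^c|Q|)$. Each point lies in $Q$ for at most $R^4$ of these triples $(\sigma,\tau,Q)$, since all the tops involved belong to $\Lambda$ of the smallest $Q$. So the measure removed is $O((S_1/S_2)^cR^5|G|)=O(|G|/R)$.

Now consider admissible boxes $Q$ with $|j(Q)|\le j_0$. Join $\sigma,\tau\in\Lambda(Q)$ if $\|\Phi_\sigma-\Phi_\tau\|_Q\le S_2$, and call the connected components \emph{clusters} at $Q$. If $Q\prec Q'$, each cluster at $Q'$ lies in a cluster at $Q$. A cluster $C$ has \emph{rank} $\nu$ if $2^\nu\le\#C<2^{\nu+1}$. There are $O(\log R)$ ranks. The rank of $(Q,\sigma)$ is that of the cluster containing $\sigma$.

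A cluster of rank $\nu$ is \emph{centered} if it contains a set of $2^\nu$ tops with diameter at most $1$ in $\|\cdot\|_Q$. Any two such sets intersect. A \emph{root} $\rho$ is a centered cluster at a box $Q_\rho$ that contains no centered cluster of the same rank at $\widehat Q_\rho$. For each root, fix such a set $K_\rho$ of $2^\nu$ tops, and let $\Phi_\rho$ be the polynomial of one of them. The \emph{tree} $\cT_\rho$ consists of those $Q\subset Q_\rho$ at which the cluster containing $K_\rho$ still has rank $\nu$. With a box $Q$ it contains all boxes between $Q$ and $Q_\rho$. Thus $J_\rho(x)=\{j:I_j(x)\in\cT_\rho\}$ is an interval. Passing repeatedly to parents shows that every centered cluster at $Q$ contains $K_\rho$ for a root $\rho$ with $Q\in\cT_\rho$.

For $\sigma\in\Lambda(Q)$, call $(Q,\sigma)$ a \emph{fringe} pair if $\|\Phi_\sigma-\Phi_\rho\|_Q>S_1^{1/2}$ for all roots $\rho$ with $Q\in\cT_\rho$.

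\begin{lemma}\label{comb}
\begin{enumerate}
\item[(i)] If $\rho\ne\rho'$ are roots of the same rank, and $Q_\rho=Q_{\rho'}$ or $\widehat Q_\rho\prec Q_{\rho'}$, then $K_\rho\cap K_{\rho'}=\emptyset$.
\item[(ii)] If $(Q,\sigma)$ is a fringe pair, $(Q',\sigma')$ has the same rank, $Q\prec Q'$ and $j(Q)\le j(Q')-L_3$, then $\|\Phi_\sigma-\Phi_{\sigma'}\|_Q>S_1^{1/2}-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The case $Q_\rho=Q_{\rho'}$ is clear. Otherwise, suppose the sets meet. The cluster at $\widehat Q_\rho$ containing $K_{\rho'}$ then lies in the cluster $\rho$. It has the same rank and is centered, so $\rho$ is not a root.

(ii) We may assume that $\sigma,\sigma'$ lie in one cluster $C$ at $Q$. The cluster $C'$ of $\sigma'$ at $Q'$ has diameter at most $R^2S_2$ there, and hence at most $1$ at $Q$. So $C$ is centered, and $C'$ meets $K_\rho$ for some root with $Q\in\cT_\rho$. It follows that $\|\Phi_{\sigma'}-\Phi_\rho\|_Q\le2$.
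\end{proof}

Let $x\notin\Omega$ and $P\in\cP$. Call $j$ a \emph{tree scale} if $j\in J_\rho(x)$ and $\|P-\Phi_\rho[x]\|_j\le S_1$ for some root $\rho$. By \eqref{generic} and Lemma \ref{comb}(i), this root is unique, and as $j$ varies at most one root of each rank occurs. Let $\mathcal J(x,P)$ consist of the tree scales and the captured scales.

Suppose $j$ is captured but is not a tree scale. By \eqref{sub}, every capturing top forms a fringe pair with $I_j(x)$. We assign $j$ to $\beta=(I_j(x),\nu)$, where $\nu$ is the least rank of these pairs, and write $\chi_\beta(x,P)$ for the indicator function of this event. One top captures all the captured scales. So by Lemma \ref{comb}(ii) with $\sigma=\sigma'$, at most $O(L_3\log R)$ of the numbers $\chi_\beta(x,P)$ are nonzero. Writing
\[
W_J^P=\sum_{j\in J,\ \|P\|_j\le S_1}T_j^P,
\]
and $Q_\beta$, $j_\beta$ for the box and scale of $\beta$, we get from \eqref{symm}
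\begin{equation}\label{decomp}
U_J^Pf(x)=\sum_\rho e^{-i\Phi_\rho(x)}W^{P-\Phi_\rho[x]}_{J\cap J_\rho(x)}(e^{i\Phi_\rho}f)(x)+\sum_{\beta:\,j_\beta\in J}\chi_\beta(x,P)T^P_{j_\beta}f(x).
\end{equation}
For each $(x,P)$, the number of terms present is $\lessapprox1$.

A ball of radius at least $1$ in $\|\cdot\|_j$ meets a line $\{P+Nt^d\}$ either not at all or in an interval of $N$ of length at least $2^{1-jd}$. Along such a line, $\chi_\beta$ is a Boolean combination of $O(\log R)$ unions of such intervals. Hence Lemma \ref{short} applies to it with $n=O(\log R)$.

\subsection{A Bessel inequality}
We refer to both the roots and the pairs $\beta$ as \emph{blocks}. To a block $\alpha$ we attach a set of phases and a partition $\cI_\alpha$ of $Q_\alpha^+$ into boxes.

For $\beta=(Q,\nu)$, let $K_\beta$ be the set of all $\sigma$ such that $(Q,\sigma)$ is a fringe pair of rank $\nu$. We discard $\beta$ if this set is empty. The phases are the $\Phi_\sigma$ with $\sigma\in K_\beta$, and $\cI_\beta$ consists of boxes of scale $j(Q)-L_1$.

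For a root $\rho$ the only phase is $\Phi_\rho$. For $y\in Q_\rho^+$, let $k(y)$ be the least scale of a box $Q\in\cT_\rho$ with $y\in Q^+$. Since the tree contains all intermediate boxes, $k(\cdot)$ is constant on $I_{k(y)-1}(y)$. So the boxes $I_{k(y)-L_2}(y)$ form a partition $\cI_\rho$.

On each $I\in\cI_\alpha$, with normalized measure, form the operator $\sum_\Phi\langle\cdot,e^{-i\Phi}\rangle e^{-i\Phi}$, summed over the phases of $\alpha$. Let $\pi_\alpha$ act on $L^2(I)$ as its spectral projection for the interval $(R^{-12},\infty)$, and let $\pi_\alpha f=0$ outside $Q_\alpha^+$. There are at most $R^2$ phases. So, with normalized norms on $I$,
\begin{equation}\label{reg}
|\langle f-\pi_\alpha f,e^{-i\Phi}\rangle|\le R^{-6}\|f\|,\qquad\pi_\alpha f=\sum_\Phi a_\Phi e^{-i\Phi}\quad\text{with}\quad\sum_\Phi|a_\Phi|\le R^7\|\pi_\alpha f\|.
\end{equation}
For a root, $g_\rho:=e^{i\Phi_\rho}\pi_\rho f$ is simply the average of $e^{i\Phi_\rho}f$ over the boxes of $\cI_\rho$.

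\begin{lemma}\label{bessel}
We have $\sum_\alpha\one_{Q_\alpha^+}\lessapprox R^2$, and for every $w\ge0$,
\[
\sum_\alpha\sum_{I\in\cI_\alpha}\Big(\frac1{|I|}\int_Iw\Big)\int_I|\pi_\alpha f|^2\lessapprox\int|f|^2\,\E^*w.
\]
\end{lemma}

\begin{proof}
Split the blocks into $O(L_3\log R)$ classes, so that within a class they have the same type and rank, the scales $j(Q_\alpha)$ are congruent modulo $L_3$, and distinct boxes of equal scale have disjoint $Q^+$. Fix a class. By Lemma \ref{comb}, distinct blocks with $Q_\alpha^+\cap Q_{\alpha'}^+\ne\emptyset$ have $K_\alpha\cap K_{\alpha'}=\emptyset$. At a given point, these sets all lie in $\Lambda$ of the smallest box. So the overlap is at most $R^2$.

Let $\alpha\ne\alpha'$ have phases $\Phi,\Phi'$, and let $I\in\cI_\alpha$, $I'\in\cI_{\alpha'}$ with $I\subset I'$. We claim that
\begin{equation}\label{sep}
\Big|\int_Ie^{i(\Phi-\Phi')}\Big|\le R^{-16}|I|.
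\end{equation}
For fringe blocks this follows from Lemma \ref{comb}(ii), \eqref{scale} and \eqref{poly}. For roots, $I$ arises from a box $Q\in\cT_\alpha$ of scale $j(I)+L_2\le j(Q_{\alpha'})$. We have $Q\prec Q_{\alpha'}$, after exchanging the roots if necessary when $I=I'$. The disjoint sets $K_\alpha,K_{\alpha'}$ do not both fit into a cluster of their rank. So they lie in different clusters at $Q$, and $\|\Phi-\Phi'\|_Q>S_2$. Again \eqref{sep} follows.

Let $h_\alpha$ lie in the range of $\pi_\alpha$, and let $H_\alpha$ equal its normalized $L^2$ norm on each $I\in\cI_\alpha$. By \eqref{reg}, \eqref{sep} and the overlap bound,
\[
\sum_{\alpha\ne\alpha'}|\langle h_\alpha,h_{\alpha'}\rangle|\le R^{-2}\int\Big(\sum_\alpha H_\alpha\Big)^2\le\sum_\alpha\|h_\alpha\|_2^2.
\]
By duality, $\sum_\alpha\|\pi_\alpha f\|_2^2\le2\|f\|_2^2$. A box on which $w$ has average greater than $\lambda$ lies in $\{\E^*w>\lambda\}$. So it remains to apply this inequality to $f\one_{\{\E^*w>\lambda\}}$ and integrate in $\lambda$.
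\end{proof}

\begin{lemma}\label{replace}
Replacing $f$ by $\pi_\alpha f$ in each term of \eqref{decomp} causes an error bounded by a function $\mathcal E$, independent of $J$ and $P$, with $\|\mathcal E\|_2\lesssim R^{-2}\|f\|_2$.
\end{lemma}

\begin{proof}
For a fringe block $\beta$ of scale $j$, \eqref{symm} and \eqref{parts} bound the error by $CR\max_{\sigma\in K_\beta}B_jv_\sigma$, where $v_\sigma=e^{i\Phi_\sigma}(f-\pi_\beta f)\one_{Q_\beta^+}$. By \eqref{sq} and \eqref{reg},
\[
\|B_jv_\sigma\|_2\lesssim2^{-L_1/2}\|v_\sigma\|_2+\|\E_{j-L_1}v_\sigma\|_2\lesssim R^{-6}\|f\one_{Q_\beta^+}\|_2.
\]
For a root, let $v=e^{i\Phi_\rho}f\one_{Q_\rho^+}-g_\rho$ and $v_j=v-\E_{j-L_2}v$. If $j\in J_\rho(x)$, then $v=v_j$ on $I_j(x)^+$. So for $J\subset J_\rho(x)$, by \eqref{parts},
\[
|W_J^Pv(x)|\lesssim\Big|\sum_{j\in J}T_jv_j(x)\Big|+S_1\sup_jB_jv_j(x)\lesssim\sum_u\sum_{s\le-L_2}\cU_{u,s}v(x)+S_1\sup_jB_jv_j(x).
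\]
We estimate this by \eqref{Uus} and \eqref{sq}. Thus each block $\alpha$ gives an error of norm $O(R^{-4}\|f\one_{Q_\alpha^+}\|_2)$. Now use Cauchy--Schwarz over the terms present, and the overlap bound.
\end{proof}

\subsection{The tree operator}
Put $L=L_2$. Let $n=n(P)$ be the largest integer with $\|P\|_n\le S_1$, and let $d_n=\E_{n-2L}g-\E_{n+L}g$. Then
\begin{equation}\label{tree}
W_J^Pg=\sum_{\substack{j\in J\\j\le n-L}}T_jg+\sum_{\substack{j\in J\\n-L<j\le n}}T_j^Pd_n+\mathfrak m_J(P)\,\E_{n+L}g+O(\mathcal Eg)=:\mathbf I+\mathbf{II}+\mathbf{III}+O(\mathcal Eg),
\end{equation}
where $\mathcal Eg$ is independent of $J,P$ and $\|\mathcal Eg\|_2\lesssim R^{-4}\|g\|_2$. If $P=0$, then $n=\infty$ and only $\mathbf I$ is present.

To verify \eqref{tree}, note that by \eqref{triv}, dropping the phase for $j\le n-L$ costs $O(S_12^{-L}\mathscr Mg)$. For $n-L<j\le n$, we discard $g-\E_{n-2L}g$ and replace $\E_{n+L}g$ by its value at $x$. By \eqref{parts} and \eqref{sq}, the supremum over $n$ of these errors has norm $O(LS_12^{-L/2}\|g\|_2)$. Finally, completing the sum of the $T_j^P1$ to $\mathfrak m_J(P)$ costs $O((S_12^{-L}+S_1^{-c})\E^*g)$.

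\subsection{Proof of Proposition \ref{prop}}

\emph{Part (a).} Let $\tau$ capture the largest scale in $J(x)$. By \eqref{symm} and \eqref{triv},
\[
|Tf(x)|\lesssim(\log R)\mathscr Mf(x)+\cU(e^{i\Phi_\tau}f\one_{Q_\tau^+})(x).
\]
Only admissible $Q_\tau$ occur. The corresponding $Q_\tau^+$ have overlap $O(R^2)$, because the tops present at a point belong to $\Lambda$ of the $O(1)$ smallest boxes there. Bound the supremum over $\tau$ by an $\ell^s$ norm with $s$ large. Theorem \ref{thmB} gives the bound $O(R^{2/s})$.

\emph{Part (b).} Here $T^{P_x}_{J(x)}=U^{P_x}_{J(x)}$. By Lemmas \ref{bessel} and \ref{replace} and Cauchy--Schwarz, it suffices to bound the term of each block $\alpha$ in $L^2(G')$ by $\lessapprox\Gamma^{-c}\|\pi_\alpha f\|_2$. For fringe blocks this is \eqref{decay}.

Fix a root and put $g=g_\rho$. Replace $P_x$ by $P_x-\Phi_\rho[x]$ and $J(x)$ by $J(x)\cap J_\rho(x)$; this preserves lightness. Since $\sum_n\|d_n\|_2^2\lesssim L\|g\|_2^2$, the term $\mathbf{II}$ is controlled by \eqref{decay}.

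Consider the pairs $(x,j)$ with $x\in G'$, $j\in J(x)$ and $\|P_x\|_j\le\Gamma$. Let $E$ be the set of these $x$, and $\mathcal C$ the family of these boxes $I_j(x)$. On $G'\setminus E$ we have $\mathbf I=0$ and $|\mathbf{III}|\lesssim\Gamma^{-c}\E^*g$. Cover $E$ by maximal boxes $K$ containing no member of $\mathcal C$. Each of our pairs with $x\in K$ has $j>j(K)$, so $\|P_x\|_{j(K)+1}\le\Gamma$ on $E\cap K$. Since $\widehat K$ contains a member of $\mathcal C$, \eqref{light} with $\Phi=0$ gives
\[
|E\cap K|\lesssim|K|/\Gamma.
\]
On $E\cap K$ we have $|\mathbf{III}|\lesssim\inf_K\E^*g$, so $\|\mathbf{III}\|_{L^2(E)}\lesssim\Gamma^{-1/2}\|g\|_2$. Also $|\mathbf I|\le\sum_{u,s}\Psi_{u,s}$ on $E$, where on $K$ we set
\[
\Psi_{u,s}=\sup_{J\subset(j(K),\infty)}\Big|\sum_{j\in J}\Delta_{j+u}T_j\Delta_{j+s}g\Big|\le\cU_{u,s}g.
\]
This function is constant on boxes of scale $j(K)-|u|$. Hence
\[
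\|\Psi_{u,s}\|_{L^2(E)}^2\lesssim\min(1,2^{(m+1)|u|}/\Gamma)\,\|\cU_{u,s}g\|_2^2,
\]
and summing by means of \eqref{Uus} gives $\|\mathbf I\|_{L^2(E)}\lesssim\Gamma^{-c}\|g\|_2$.

\emph{Part (c).} We may assume that $f$ is supported in $\bigcup Q_\tau^*$, so that $\|f\|_2\lesssim R^{1/2}|G|^{1/2-1/p}\|f\|_p$. Since $M\le R$, the errors in Lemma \ref{replace} and \eqref{tree} are then acceptable. Each increment of \eqref{decomp} involves $\lessapprox1$ blocks. So it suffices to bound the sum over blocks of $\int_{G'}(V^2_M)^2$ by $\lessapprox|G|^{1-2/p}\|f\|_p^2$. Let $w=\sup_jA_j^*\one_G$. By Theorem \ref{thmA}, both $w$ and $\E^*w$ have $L^{(p/2)'}$ norm $O(|G|^{1-2/p})$.

For a root, the function $N\mapsto n(P+Nt^d)$ is monotone on each of two complementary half-lines. By Lemmas \ref{short} and \ref{const}, for any fixed $r>2$ in the definition of $\cU$,
\[
V^2_M(\mathbf I)+V^2_M(\mathbf{III})\lessapprox M^{1/2-1/r}\,\cU g_\rho,\qquad V^2(\mathbf{II})^2\lessapprox\sum_n\sum_{n-L<j\le n}A_j(|d_n|^2).
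\]
The integral of the last expression over $G$ is $\lessapprox\int|\cU g_\rho|^2w$. Lemma \ref{bessel} and duality give $\|(\sum_\rho|g_\rho|^2)^{1/2}\|_p\lessapprox\|f\|_p$. So H\"older's inequality and Theorem \ref{thmB}, with $r$ close to $2$, bound the sum over the roots.

For a fringe block with box $Q$ and scale $j$, Lemma \ref{short} bounds the contribution by $\lessapprox\int|\pi_\beta f|^2w_\beta$, where $w_\beta=A_j^*\one_{G\cap Q}\le w$. If we replace $w_\beta$ by $\E_{j-L_1}w_\beta$, Lemma \ref{bessel} bounds the sum as required. To estimate the difference, note that $w_\beta$ is bounded and supported in $Q^+$. The adjoint of \eqref{smooth} and the bound \eqref{reg} give
\[
\|w_\beta-\E_{j-L_1}w_\beta\|_{(p/2)'}\lesssim2^{-cL_1}|Q|^{1-2/p},\qquad\|\pi_\beta f\|_p\le R^7\|f\one_{Q^+}\|_p.
\]
By H\"older's inequality and the overlap bound, the differences sum to $\lessapprox2^{-cL_1}R^{17}|G|^{1-2/p}\|f\|_p^2$. This is acceptable by the choice of $L_1$. \qed

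\section{The single-scale estimate: Lemma \ref{key}}\label{sec:single}

The two signs of $t$ are treated alike, so we integrate over $t\in[1/2,2]$ only. We may assume that $P_x$ is bounded. For $E'\subset E$, write $T_{E'}f(x)=\one_{E'}(x)T_0^{P_x}f(x)$. Operator norms are taken on $L^2$.

Let $\cS$ be the space of polynomial vector fields $\xi$ on $\R^2$ such that
\[
\xi[x](t):=\xi(x+\ga(t))\cdot\ga'(t)
\]
has degree less than $D$ for all $x$. It is closed under partial derivatives. Differentiating in $t$ shows that $\xi(x+\ga(t))\cdot\ga''(t)$, and therefore $\xi(x+\ga(t))$, has bounded degree in $t$. So $\cS$ is finite-dimensional, for the same reason as $\cQ$. Its curl-free elements form $\nabla\cQ$. Hence $\operatorname{dist}(\xi,\nabla\cQ)\lesssim\kappa(\xi):=\|\operatorname{curl}\xi\|$. Put
\[
E(\xi,\mu)=\{x\in E:\|P_x'-\xi[x]\|\le\mu\},
\]
where $P_x'$ is the derivative in $t$. By \eqref{symm}, when studying this set we may normalize so that $\|\xi\|\lesssim\kappa(\xi)$.

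\begin{lemma}\label{step}
Let $\delta=1/100$. There are $0<\delta_1\le\delta/4$ and $c_1>0$ such that the following hold for large $\mu$.
\begin{enumerate}
\item[(a)] If $\kappa(\xi)\ge\mu^{2-\delta}$, then $\|T_{E(\xi,\mu)}\|\le\mu^{-c_1}$.
\item[(b)] For each $\theta>0$ there are $\theta'>0$ and $\mu_\theta$ with this property. If $\mu\ge\mu_\theta$, $\|\xi\|\lesssim\mu^{2-\delta}$, $E'\subset E(\xi,\mu)$ and $\|T_{E'}\|\ge\mu^{-\theta'}$, then $|E'\cap E(\xi',\mu^{1-\delta_1})|\ge\mu^{-\theta}$ for some $\xi'\in\cS$ with $\|\xi'-\xi\|\le\mu^{3/2}$.
\item[(c)] If $\|\xi^1\|,\|\xi^2\|\lesssim\mu^{2-\delta}$, $\|\xi^1-\xi^2\|\ge\mu^{1-\delta_1/2}$ and $E_k\subset E(\xi^k,\mu^{1-\delta_1})$, then $\|T_{E_1}T_{E_2}^*\|\le\mu^{-c_1}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{key}]
Let $\mathcal N(\mu)=\sup_\xi\|T_{E(\xi,\mu)}\|$. We claim that for large $\mu$,
\begin{equation}\label{induct}
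\mathcal N(\mu)\le\mathcal N(\mu^{1-\delta_1/4})+O(\mu^{-c}).
\end{equation}
By (a) we need only consider $\|\xi\|\lesssim\mu^{2-\delta}$. Fix $\theta<\min(\delta_1,c_1)/8$. Repeated use of (b) partitions $E(\xi,\mu)$ into a set on which the norm is at most $\mu^{-\theta'}$, and at most $\mu^\theta$ sets $E_k\subset E(\xi^k,\mu^{1-\delta_1})$. Join $k$ and $k'$ if $\|\xi^k-\xi^{k'}\|<\mu^{1-\delta_1/2}$. The union of the sets in one connected component lies in some $E(\xi',\mu^{1-\delta_1/4})$. By (c), the operator $T_{\bigcup E_k}T_{\bigcup E_k}^*$ is block diagonal over the components up to an error $\mu^{2\theta-c_1}$. This proves \eqref{induct}.

We may assume $R$ is large. Start with $\mu>R$ such that $E=E(0,\mu)$, and iterate until $R^{1/4}\le\mu\le R^{1/3}$. The errors sum to $O(R^{-c})$. For this final $\mu$ and any $\xi$, either (a) applies, or $E(\xi,\mu)\subset\{\|P_x-\Phi[x]\|_0\le R\}$ for some $\Phi\in\cQ$. In the second case \eqref{improve} gives the bound $O(R^{-1/6})$.
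\end{proof}

\subsection{Dense sets}
We prove (a) and (b) by contradiction, along a sequence of data with $\mu\to\infty$. In the rest of this section $X\lessapprox Y$, or $X=\tO(Y)$, means $|X|\le\mu^{o(1)}Y$ uniformly in all free variables. A subset of a Euclidean space is \emph{dense} if its points are $\tO(1)$ and its measure is $\gtrapprox1$. We use three facts, each a bounded number of times.
\begin{enumerate}
\item[(D1)] After discarding small fibers of a projection, we may assume that all nonempty fibers of a dense set are dense. The part lying over any dense subset of the base is then dense.
\item[(D2)] By H\"older's inequality, the tuples of a fixed number of points in a common fiber form a dense set. We may also require these points to be $\gtrapprox1$ apart. By Fubini's theorem we may then freeze some of the variables.
\item[(D3)] By \eqref{poly}, a polynomial of bounded degree that is $\tO(\eta)$ on a dense set has norm $\tO(\eta)$.
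\end{enumerate}

The following lemma solves the sublevel set problem. Its proof is deferred to Section \ref{sec:rigid}.

\begin{lemma}\label{rigid}
There is $0<c_0<1$ with the following property. Let $\ep$ be a fixed negative power of $\mu$. Let $\zeta:\R^2\to\R^2$, and let $q_x$ be polynomials of degree less than $D$ with $\|q_x\|\le1$. Suppose that
\begin{equation}\label{eq}
\zeta(x+\ga(t))\cdot\ga'(t)=q_x(t)+\tO(\ep)
\end{equation}
on a dense set $Z\subset[0,1]^2\times[1/2,2]$. Then there is $\xi\in\cS$ with $\|\xi\|\lessapprox1$ such that $\|q_x-\xi[x]\|\lessapprox\ep^{c_0}$ for a dense set of $x$ in the projection of $Z$.
\end{lemma}

\subsection{Proof of Lemma \ref{step}}
We first observe that if $\widehat F(v)=0$ for $|v|\le\Lambda$, and $1/\Lambda\le\sigma\le1$, then
\begin{equation}\label{high}
\int_{1/4}^3\int\Big|\avg_{0<s<\sigma}F(x+\ga(t+s))\Big|^2dx\,dt\lesssim\big(\sigma+(\Lambda\sigma)^{-1/2}\big)\|F\|_2^2.
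\end{equation}
Indeed, $v\cdot\ga'(t)$ is monotone, and it exceeds $(\Lambda\sigma)^{-1/2}|v|$ in size outside an interval of length $O((\Lambda\sigma)^{-1/2})$. So \eqref{high} follows from Plancherel's theorem and the first derivative test.

\emph{Parts (a) and (b).} In (a) we may increase $\mu$ so that $\kappa(\xi)=\mu^{2-\delta}$. If either assertion fails, there is a sequence with $\|\xi\|\lesssim\mu^{2-\delta}$, $E'\subset E(\xi,\mu)$ and $\|T_{E'}\|\gtrapprox1$. By \eqref{improve} there is $f$ with $|f|\le1$, supported in a fixed ball, such that $\|T_{E'}f\|_1\gtrapprox1$. Set
\[
(h,\ell)=(\mu^{2\delta/3-1},\mu^{\delta-1})\ \text{ in (a)},\qquad(h,\ell)=(\mu^{\delta/4-1},\mu^{\delta/2-1})\ \text{ in (b)}.
\]
Tile the plane by squares $B$ of side $\ell$ and center $y_B$, and put $\kappa_B=\operatorname{curl}\xi(y_B)$. By Taylor's formula there is a quadratic polynomial $\Phi_B$ such that, for $y\in B$,
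\[
\xi(y)\cdot\ga'(t)=\nabla\Phi_B(y)\cdot\ga'(t)+k(y,t)+O(\mu^\delta),\qquad k(y,t):=\tfrac12\kappa_B\det(y-y_B,\ga'(t)).
\]
Let $F=e^{i\Phi_B}f$ on $B$, and $w_x=P_x'-\xi[x]$. Write $y=x+\ga(t)$. The quantity $w_x(t)+k(y,t)$ is $O(\mu)$, and it varies by $O(\mu^\delta)$ along an arc of length $O(h)$ inside a square. Only a proportion $O(h/\ell)$ of such arcs cross a boundary. Averaging over these arcs, we find
\begin{equation}\label{window}
\int_{E'}\int\Big|\avg_{0<s<h}F(x+\ga(t+s))e^{is(w_x(t)+k(y,t))}\Big|\,dt\,dx\gtrapprox1.
\end{equation}

The exponential is constant up to $O(\mu^{-\delta/2})$ on intervals of length $\sigma\approx\mu^{-1-\delta/2}$. So by \eqref{high} we may cut $F$ off smoothly to frequencies $O(\mu^{1+\delta})$. Then $F$ is bounded and $O(\mu^{1+\delta})$-Lipschitz, and we may replace $x+\ga(t+s)$ by $y+s\ga'(t)$.

Now square the integrand and expand it as an average over $s,s'$. For fixed $s,s'$ it is the product of $e^{i(s-s')w_x(t)}$ and a bounded function of $(y,t)$. Each factor is $O(\mu^{2\delta})$-Lipschitz in $t$ when $x$, respectively $y$, is fixed. Freeze this dependence on intervals of length $\mu^{-3\delta}$, apply \eqref{smooth}, and unfreeze. This replaces the function of $y$ by its average over each $B$, with error $O(\mu^{-\delta}+\mu^{3\delta}\ell^{1/2})$. Thus, with $B$ the square containing $x+\ga(t)$,
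\begin{equation}\label{Y}
\int_{E'}\int Y_B(t,w_x(t))\,dt\,dx\gtrapprox1,\qquad Y_B(t,w)=\avg_{y\in B}\Big|\avg_{0<s<h}F(y+s\ga'(t))e^{is(w+k(y,t))}\Big|^2.
\end{equation}
Up to $O(h/\ell)$, we may replace $F$ in $Y_B$ by $F_B=F\one_B$ and integrate over all $y$, keeping the formula for $k$ on $B$.

In case (a), it follows that $Y_B(t,w)\le\avg_{s,s'}|\mathcal A_B((s-s')\ga'(t))|+O(h/\ell)$, where
\[
\mathcal A_B(v)=\frac1{|B|}\int F_B(y+v)\overline{F_B(y)}\,e^{i\kappa_B\det(y-y_B,v)/2}\,dy.
\]
Twisted convolution is bounded from $L^2\times L^2$ to $L^2$ \cite[Chapter 1]{Fol}, so by scaling $\|\mathcal A_B\|_2^2\lesssim1/|\kappa_B|$. The vector $v=(s-s')\ga'(t)$ has density $O(1/(h|v|))$ on $|v|\lesssim h$. Hence
\[
\int\sup_wY_B(t,w)\,dt\lesssim(|\kappa_B|h^2)^{-c}+h/\ell.
\]
By \eqref{poly}, $|\kappa_B|h^2\ge\mu^{\delta/6}$ except on squares of total area $O(\mu^{-c})$ in the relevant ball. This contradicts \eqref{Y}.

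In case (b), $sk(y,t)=O(\mu^{-\delta/4})$ can be dropped. Plancherel's theorem bounds $Y_B(t,w)$ by
\[
C\int(1+h|v\cdot\ga'(t)+w|)^{-2}\,\frac{|\widehat{F_B}(v)|^2}{|B|}\,dv+O(\mu^{-c}),
\]
and the measure in this integral has mass $O(1)$. So \eqref{Y} lets us choose one frequency $v_B$ for each $B$ such that $v_B\cdot\ga'(t)+w_x(t)=\tO(1/h)$ on a dense subset of $E'\times[1/2,2]$. Apply Lemma \ref{rigid} with $\zeta=-v_B/\mu$ on $B$, $q_x=w_x/\mu$ and $\ep=\mu^{-\delta/4}$. It gives a field $\tilde\xi$, and $\xi'=\xi+\mu\tilde\xi$ satisfies the conclusion of (b) with $\delta_1=c_0\delta/8$. This is the desired contradiction.

\emph{Part (c).} Use squares $B$ of side $\ell\approx\mu^{\delta_1-1}$, subdivided into squares of side $\ell'\approx\mu^{0.7\delta_1-1}$. Let $\E$ average over the small squares. Put $\phi_k(y)=\xi^k(y_B)\cdot y$ on $B$, and define the orthogonal projections $\Pi_kf=e^{-i\phi_k}\E(e^{i\phi_k}f)$.

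Let $|f|\le1$ be supported in a fixed ball, and let $F=e^{i\phi_k}(f-\Pi_kf)$. For $x\in E_k$, the function $P_x(t)-\phi_k(x+\ga(t))$ varies by $O(\mu^{-c})$ on intervals of length $\sigma=\mu^{0.9\delta_1-1}$, as long as the arc stays in one square $B$. As in \eqref{window},
\[
\|T_{E_k}(f-\Pi_kf)\|_1\lesssim\int_{E_k}\int\Big|\avg_{0<s<\sigma}F(x+\ga(t+s))\Big|\,dt\,dx+\mu^{-c}.
\]
Since $\E F=0$, the part of $F$ with frequencies below $\Lambda=\mu^{1-0.8\delta_1}$ has $L^2$ norm $O(\Lambda\ell')$. The rest is controlled by \eqref{high}. By \eqref{improve} we conclude that $\|T_{E_k}-T_{E_k}\Pi_k\|\lesssim\mu^{-c}$.

By \eqref{poly}, $|(\xi^1-\xi^2)(y_B)|\ge\mu^{1-0.6\delta_1}$ except on squares of total area $O(\mu^{-c})$ in the relevant ball. On the other squares $\Pi_1\Pi_2$ has norm $O(\mu^{-0.1\delta_1})$. The exceptional squares are handled by \eqref{improve}, and (c) follows. \qed

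\subsection{Proof of Lemma \ref{rigid}}\label{sec:rigid}
We need a local statement, proved in Section \ref{sec:affine}.

\begin{lemma}\label{affine}
Let $\eta>0$. Let $z$ be a bounded $\R^2$-valued function on a subset of $[0,1]^2$, and let $\omega=\tO(1)$ be a real function. Suppose that
\begin{equation}\label{K}
\big(z(u+s(1,\theta))-z(u)\big)\cdot(1,\theta)=s\,\omega(\theta)+\tO(\eta)
\end{equation}
for a dense set of $(u,\theta,s)$. Then $z$ is within $\tO(\eta)$ of an affine map on a dense subset of its domain.
\end{lemma}

We refine $Z$ several times, keeping it dense. Write $y=x+\ga(t)$, and let $X,Y$ be the current projections of $Z$ to $x$ and $y$. By (D1) and (D3) we may assume $\zeta=\tO(1)$ on $Y$. Put $\rho=\ep^{1/2}$ and $\eta=\rho^{1/(4D+12)}$, and tile the plane by squares of side $\rho$.

\emph{Step 1: local constancy.} We arrange that $q_x$ on $X$ and $\zeta$ on $Y$ oscillate by $\tO(\eta)$ in each square. Divide the ranges of $q$, $\zeta$ and $t$ into cells of size $\eta$. This gives $\tO(\eta^{-D-3})$ triples consisting of a subset $X_a$ of $X$, a subset $Y_b$ of $Y$ and an interval $I$. Summing over the triples that occur in $Z$,
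\[
\sum\int\int_I\one_{X_a}(x)\one_{Y_b}(x+\ga(t))\,dt\,dx\ge|Z|.
\]
By \eqref{smooth}, replacing both indicator functions by their averages over squares costs $\tO(\rho^{1/4})$ in total. So, if $x'$ and $y'$ are chosen independently in the squares of $x$ and $x+\ga(t)$, then with probability $\gtrapprox1$ we have $x'\in X$, $y'\in Y$ and $\zeta(y')\cdot\ga'(t)=q_{x'}(t)+\tO(\eta)$.

Duplicate $x'$ by Cauchy--Schwarz and use (D3). We get $\|q_{x'}-q_{x''}\|\lessapprox\eta$ for a proportion $\gtrapprox1$ of the pairs in a common square. Freezing $x''$ in each square gives the required dense subset of $X$, to which we restrict by (D1). Repeating the argument with $y'$ duplicated treats $\zeta$. By pigeonholing, we also arrange that the squares meeting $X$ are at least $C\rho$ apart.

\emph{Step 2: local linearity.} Let $(x,t),(x,t+s)\in Z$, and suppose that the corresponding points $y,y'$ lie in one square $B$. Then $y'-y=s(1,\theta)$ with $(1,\theta)=\ga'(t)+O(\rho)$. Subtracting the two instances of \eqref{eq} gives
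\begin{equation}\label{local}
(\zeta(y')-\zeta(y))\cdot(1,\theta)=s\big(q_x'(t)-\zeta(y)\cdot\ga''(t)\big)+\tO(\rho\eta).
\end{equation}
The pair $(B,\theta)$ determines $t$ up to $O(\rho)$, and so determines the square of $x$. By Step 1, the coefficient of $s$ is $\omega_B(\theta)+\tO(\eta)$ for some function $\omega_B=\tO(1)$.

We may assume that every square meeting $Y$ carries $\gtrapprox\rho^2$ of the measure of $Z$. By (D2), Lemma \ref{affine} then applies to $\zeta/\rho$ on each such square, after rescaling. Its conclusion is uniform in $B$, since we may apply it to the worst square for each $\mu$. After a refinement, $\zeta$ is within $\tO(\rho\eta)$ of an affine map on $Y\cap B$, with linear part $A_B=\tO(\eta/\rho)$. Keep only those $(x,t)$ that have a partner as in \eqref{local} with $|s|\gtrapprox\rho$. On the new set $Z$,
\begin{equation}\label{diff}
\zeta(y)\cdot\ga''(t)=q_x'(t)-A_B\ga'(t)\cdot\ga'(t)+\tO(\eta).
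\end{equation}

\emph{Step 3: both components of $\zeta$.} By (D2) there are $h_1,h_2=O(\rho)$ with $|\det(h_1,h_2)|\gtrapprox\rho^2$ such that, for a dense set of $(x,t)\in Z$, both $(x+h_k,t)$ lie in $Z$ and both $y+h_k$ lie in the square of $y$. On this set, \eqref{eq} gives
\[
A_Bh_k\cdot\ga'(t)=q_{x+h_k}(t)-q_x(t)+\tO(\rho\eta).
\]
The coordinates of $\ga'(t)$ in the basis $h_1,h_2$ are polynomials of size $\tO(1/\rho)$. So for fixed $x$, the right side of \eqref{diff} is a polynomial in $t$ of bounded degree, up to $\tO(\eta)$. Since $\det(\ga',\ga'')=m(m-1)t^{m-2}$, the same is true of the vector $t^{m-2}\zeta(x+\ga(t))$.

\emph{Step 4: interpolation.} Take two elements of $Z$ with the same $y$ and parameters $s<t$. Write $y=x_0+\ga(s)+\ga(t)$, freeze $x_0$, and translate so that $x_0=0$. On a dense set of $(s,t)$, the function $(st)^{m-2}\zeta(\ga(s)+\ga(t))$ is within $\tO(\eta)$ of a polynomial of degree less than some fixed $n$ in each variable separately.

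By (D2), applied twice, this set contains a dense family of grids $\{s_0,\dots,s_n\}\times\{t_0,\dots,t_n\}$ with separated nodes. Freeze all nodes but $s_0,t_0$, and let $\Psi$ be the Lagrange interpolant on the frozen grid. Then $\|\Psi\|\lessapprox1$. Our function is within $\tO(\eta)$ of $\Psi$ at the points $(s_0,t_k)$ with $k\ge1$, and therefore at $(s_0,t_0)$.

The map $(s,t)\mapsto\ga(s)+\ga(t)$ is an analytic diffeomorphism of $\{1/2<s<t<2\}$ onto a connected open set $U$, with Jacobian $\approx t-s$. The functions $\Psi(s,t)/(st)^{m-2}$ form a fixed finite-dimensional space $V$ of bounded analytic semialgebraic vector fields on $U$. After refining, we have $Y\subset U$ and $\zeta=v+\tO(\eta)$ on $Y$, for some $v\in V$ with $\|v\|\lessapprox1$.

\emph{Step 5: an exact solution.} Define
\[
\mathcal Lv(y,\tau)=\partial_t^D\big[v(y+\ga(t)-\ga(\tau))\cdot\ga'(t)\big]_{t=\tau}.
\]
For fixed $x$, the semialgebraic set of $t$ with $|\mathcal Lv(x+\ga(t),t)|>\eta^{1/2}$ consists of $O(1)$ intervals. By the sublevel set estimate \cite[Lemma 3.3]{Chr}, the relation $v(x+\ga(t))\cdot\ga'(t)=q_x(t)+\tO(\eta)$ holds on a part of it of measure $\tO(\eta^{1/(2D)})$ only. Hence $|\mathcal Lv|\le\eta^{1/2}$ on a dense set. In the coordinates $(s,t,\tau)$, $\mathcal Lv$ is a rational function of bounded degree with a fixed denominator. By (D3) and linear algebra, $v$ is within $\tO(\eta^{1/2})$ of some $\xi\in V$ with $\mathcal L\xi=0$.

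Expand $\xi$ in a Taylor series at a point of $U$. Give $y_1,y_2$ the weights $1,m$, and group the terms of weighted degree $k-1$ in $\xi_1$ with those of weighted degree $k-m$ in $\xi_2$. By homogeneity, each group is annihilated by $\mathcal L$ and so lies in $\cS$. As $\cS$ is finite-dimensional, the series terminates, and $\xi\in\cS$. Finally, \eqref{eq}, (D1) and (D3) give $\|q_x-\xi[x]\|\lessapprox\eta^{1/2}$ on a dense subset of $X$. \qed

\subsection{Proof of Lemma \ref{affine}}\label{sec:affine}
Write $\equiv$ for equality up to $\tO(\eta)$. Call $\lambda\in\R$ \emph{moderate} if $\lambda$ and $1/\lambda$ are $\tO(1)$.

\emph{Step 1: separation of variables.} Freezing $u_1+s$ gives a dense set $W$ of pairs $(u,\theta)$ such that \eqref{K} holds whenever $(u,\theta)$ and $(u+s(1,\theta),\theta)$ both lie in $W$. By (D2), there are slopes $\theta_1,\theta_2$ such that a dense set of $(u,\theta)\in W$ also has $(u,\theta_1),(u,\theta_2)\in W$, with the three slopes $\gtrapprox1$ apart.

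Equation \eqref{K} says that $(z(u')-z(u))\cdot(u'-u)$ is a function of $u'-u$ homogeneous of degree two, up to $\tO(\eta|u'-u|)$. This property is preserved when we subtract from $z$ a linear map of norm $\tO(1)$. It is also preserved by $z\mapsto A^Tz\circ A$ when $\|A^{\pm1}\|\lessapprox1$. We may therefore assume that the two frozen directions are the coordinate axes, and that the homogeneous function vanishes on them. Then $z(u)\equiv(b(u_2),-a(u_1))$ for some functions $a,b$. On a dense set $W$ with moderate slopes, we have
\begin{equation}\label{K2}
b(u_2')-b(u_2)\equiv\theta\big(a(u_1')-a(u_1)\big)+(u_1'-u_1)\,\omega(\theta)
\end{equation}
whenever $(u,\theta),(u',\theta)\in W$ and $u'-u$ has slope $\theta$.

\emph{Step 2: additivity.} Fix a slope with a dense section, and consider rectangles in the coordinates $(u_2,u_2-\theta u_1)$. By (D2) and \eqref{K2},
\[
a(v+h)-a(v)\equiv a(v'+h)-a(v')
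\]
for a dense set of $(v,v',h)$. Divide the line into equal intervals, so short that outside a negligible set $\lfloor a/\eta\rfloor$ agrees with a function $\phi$ of the interval, on at least nine tenths of each interval used. By pigeonholing and Cauchy--Schwarz, $\phi$ satisfies the hypothesis of Theorem \ref{thmC} with $\delta\gtrapprox1$. Here $n$ is comparable to the number of intervals, and we may take it much larger than $\max|\phi|$.

Keep the points of agreement in the first third of each interval provided by that theorem. We obtain a dense set $A$ on which $a$ preserves, up to $\tO(\eta)$, all identities between sums of three elements. Thus $\alpha(v'-v):\equiv a(v')-a(v)$ defines a function on $A-A$, and $\alpha(s+s')\equiv\alpha(s)+\alpha(s')$ whenever all three terms are defined. By (D1) we may restrict $W$ to $u_1\in A$. In the same way, using the coordinates $(u_1,u_2-\theta u_1)$, we obtain a function $\beta$ from $b$.

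Say that a statement holds \emph{locally} if it holds for all $s\in X-X$, for some dense $X\subset\R$. Any two such difference sets contain a third, since $X\cap(X'+h)$ is dense for some $h$. Local statements may therefore be combined, and dilated by moderate numbers. Let $\Theta$ be a dense set of slopes that have dense sections in $W$ and lie in one interval $\pm[2^k,2^{k+1}]$. Applying \eqref{K2} on a single line gives, for each $\theta\in\Theta$,
\begin{equation}\label{K3}
\beta(\theta s)\equiv\theta\alpha(s)+s\,\omega(\theta)\quad\text{locally}.
\end{equation}

\emph{Step 3: a derivation.} Call a moderate $\lambda$ \emph{good} if there is a number $\partial\lambda=\tO(1)$ with
\[
\alpha(\lambda s)\equiv\lambda\alpha(s)+s\,\partial\lambda\quad\text{locally}.
\]
Every set $X-X$ contains a moderate number, so $\partial\lambda$ is unique up to $\tO(\eta)$. By additivity, a moderate sum or difference of good numbers is good, with $\partial(\lambda\pm\lambda')\equiv\partial\lambda\pm\partial\lambda'$. Substituting $s/\lambda'$ for $s$ shows that quotients of good numbers are good. By \eqref{K3}, the ratio of any $\theta,\theta'\in\Theta$ is good, and
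\begin{equation}\label{K4}
\partial\Big(\frac\theta{\theta'}\Big)\equiv\frac\theta{\theta'}\Big(\frac{\omega(\theta)}\theta-\frac{\omega(\theta')}{\theta'}\Big).
\end{equation}
For any $\lambda\in[1,2]$, the set $(\Theta-\Theta)\cap\lambda^{-1}(\Theta-\Theta)$ contains a moderate number. So $\lambda$ is a quotient of two moderate differences of good numbers. Hence \emph{every} $\lambda\in[1,2]$ is good, with uniform bounds.

Given $\lambda\in[1,2]$, choose $k\in\{1,2\}$ with $2\lambda-k\in[1,2]$. Since $\partial1\equiv0$, we have $\partial(2\lambda-k)\equiv2\,\partial\lambda$. Therefore $2\sup|\partial\lambda|\le\sup|\partial\lambda|+\tO(\eta)$. The supremum is finite, so $\partial\equiv0$ on $[1,2]$. By \eqref{K4}, $\omega(\theta)/\theta\equiv\omega_0$ on $\Theta$ for some constant $\omega_0$.

\emph{Step 4: conclusion.} Dividing \eqref{K2} by $u_2'-u_2$ gives
\[
\frac{b(u_2)-b(u_2')}{u_2-u_2'}-\frac{a(u_1)-a(u_1')}{u_1-u_1'}\equiv\omega_0
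\]
for a dense set of pairs $(u,u')$. Freeze $u'$. The first quotient then depends only on $u_2$, and the second only on $u_1$. Duplicating $u_2$ and freezing the copy shows that both are constant up to $\tO(\eta)$ on a dense set of $u$. On that set $z$ is within $\tO(\eta)$ of an affine map. \qed

\section{Deductions on the line and sharpness: Theorem \ref{sharp}}\label{sec:ded}

\subsection{Passing to the line}
Let $f_L(x,y)=h(x)\chi(y/L)$, with $h,\chi$ Schwartz functions on $\R$. As $L\to\infty$,
\[
H^P_{a,b}f_L(x,Ly)\longrightarrow\chi(y)\int_{a<|t|<b}h(x-t)e^{iP(t)}\frac{dt}t,
\]
and likewise for the principal value. By Fatou's lemma, each of our variational inequalities in the plane implies its analogue on the line. In particular the case $m=2$ gives the one-dimensional form of Theorem \ref{main}. Applying this on each line of slope one proves the remaining case $m=1$.

\subsection{Proof of Theorem \ref{sharp}}
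The examples are the usual ones; compare \cite{OSTTW,GRY}. By the above, we may assume that $V^r(N\mapsto\mathcal H_Nh)$ is bounded on $L^p(\R)$, where $\mathcal H_Nh(x)=p.v.\int h(x-t)e^{iNt^d}dt/t$. Since $\mathcal H_0$ is a multiple of the Hilbert transform, $1<p<\infty$.

Let $h\ge0$ be smooth, supported in $[-1,1]$, with integral one. For large $x$ and $0\le N\le cx^{1-d}$, we have $|x\mathcal H_Nh(x)-e^{iNx^d}|\le1/2$. Testing at $N_k=\pi kx^{-d}$ shows that the variation is $\gtrsim x^{1/r-1}$. This lies in $L^p(1,\infty)$ only if $p>r'$.

Now suppose $r\le2$. The multiplier of $\mathcal H_N$ at $\lambda>0$ is a bounded function of $N/\lambda^d$, continuous except at $N=\lambda$ when $d=1$. By \eqref{triv}, it tends to $-i\pi$ as $N/\lambda^d\to0$. As $N/\lambda^d\to\infty$, it tends to $p.v.\int e^{it^d}dt/t\in\{0,i\pi/d\}$. Take
\[
h(x)=\chi(x/L)\sum_{k=1}^ne^{iB^{2k}x},\qquad N_k=B^{(2k+1)d}\quad(0\le k\le n).
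\]
Let $L\to\infty$, and then $B\to\infty$ through the integers. We obtain
\[
\|V^2(k\mapsto\omega_1+\dots+\omega_k)\|_p\lesssim\sqrt n,
\]
where $\omega_1,\dots,\omega_n$ are independent and uniform on the unit circle. By the central limit theorem, Brownian paths on $[0,1]$ would then have finite $2$-variation almost surely. This is false \cite{Tay}. \qed

\section{Appendix: Proof of Theorem \ref{thmB}}\label{sec:app}

Let $K_j(x,y)$ be the kernel of $\Delta_{j+u}T_j\Delta_{j+s}$. Its $L^1$ norm in either variable is $O(1)$. Let $y,y'$ lie in a box $Q$. If $j+s>j(Q)$, then $K_j(\cdot,y)=K_j(\cdot,y')$. If $j+|u|+|s|\le j(Q)$, both functions are supported in $Q^+$. Hence
\[
\sum_j\int_{\R^2\setminus Q^+}|K_j(x,y)-K_j(x,y')|\,dx\lesssim1+|u|+|s|,
\]
and the same holds with the variables exchanged.

The $r$-variation of a sequence of partial sums is at most twice the $\ell^1$ norm of its terms. So $\cU_{u,s}f$ is the norm of a Banach space valued singular integral that satisfies H\"ormander's condition in both variables. The vector-valued Calder\'on--Zygmund argument \cite{RRT}, carried out with boxes in place of cubes, bounds it on $L^p(\ell^q)$ by $O(1+|u|+|s|)$ for all $1<p,q<\infty$. Interpolation with \eqref{Uus} gives exponential decay in $|u|+|s|$, and summation treats the first term of $\cU$. The other two terms are bounded on $L^2$, and the same argument applies to them with the kernels of the $\Delta_j$. \qed

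\end{document}
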